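\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbb B}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The one-phase problem for the $p$-Laplacian]{On the one-phase problem and Vitushkin's conjecture for the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if the $p$-Laplacian of a Lipschitz function in $\R^{n+1}$ is a measure, then the $n$-dimensional part of that measure is rectifiable. Two consequences hold for all $1<p<\infty$. In arbitrary domains, absolute continuity of $p$-harmonic measure on a set of finite surface measure implies rectifiability. A compact set of $\sigma$-finite surface measure is removable for Lipschitz $p$-harmonic functions if and only if it is purely unrectifiable. The rectifiability proof uses no singular integrals, and is new also for $p=2$.
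\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^{n+1}$ be a domain. Two of Bishop's questions in \cite{Bi} ask whether absolute continuity of its harmonic measure forces rectifiability. In the one-phase problem harmonic measure is compared with the Hausdorff measure $\HH^n$, and in the two-phase problem it is compared with the harmonic measure of a disjoint domain. The first was solved in \cite{AHM}, and the second by Azzam, Mourgoglou, Tolsa and Volberg \cite{AMTV}, following \cite{AMT}. Both solutions depend on the theorem of Nazarov, Tolsa and Volberg \cite{NTV1}, \cite{NTV2} that boundedness of the Riesz transform implies rectifiability. That theorem also settles the analogue of Vitushkin's conjecture for Lipschitz harmonic functions.

These arguments start by writing the gradient of a function as a singular integral of its Laplacian, which confines them to linear equations. Here we prove the underlying rectifiability theorem for nonlinear equations.

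Let $n\ge1$ and $1<p<\infty$. Let $F\in C^1(\R^{n+1})\cap C^\infty(\R^{n+1}\setminus\{0\})$ satisfy $\nabla F(0)=0$ and
\begin{equation}\label{e:F}
\Lambda^{-1}|\xi|^{p-2}I\le D^2F(\xi)\le \Lambda|\xi|^{p-2}I\qquad\text{for }\xi\ne0,
\end{equation}
for some $\Lambda\geq1$. Put $A=\nabla F$ and $\LL u=\dv A(\nabla u)$. The choice $F(\xi)=|\xi|^p/p$ gives the $p$-Laplacian $\Delta_p$. Our main result is the following.

\begin{theorem}\label{t:main}
Let $u$ be a locally Lipschitz function in an open set $U\subset\R^{n+1}$, and suppose that $\mu=\LL u$ is a signed Radon measure. Then the set
\[
S=\Bigl\{x\in U:\ \limsup_{r\to0}\frac{|\mu|(B(x,r))}{r^n}>0\Bigr\}
\]
is $n$-rectifiable. For $\HH^n$-a.e.\ $x\in S$ there are a unit vector $\nu$ and vectors $a^+\ne a^-$, depending on $x$, such that
\[
u(x+y)=u(x)+a^\pm\cdot y+o(|y|)\qquad\text{for }\pm y\cdot\nu\ge0,
\]
and $\mu|_S=(A(a^+)-A(a^-))\cdot\nu\,\HH^n|_S$.
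\end{theorem}

The first application is the one-phase problem for $p$-harmonic measure. Let $\Omega,U\subset\R^{n+1}$ be open. Let $u\in W^{1,p}(U)$ be nonnegative, $p$-harmonic in $\Omega\cap U$, and zero quasi-everywhere in $U\setminus\Omega$. Then $\omega=\Delta_pu$ is a positive measure on $\partial\Omega\cap U$, called the $p$-harmonic measure associated with $u$. When $p=2$ and $u$ is a Green function, this is harmonic measure.

\begin{theorem}\label{t:one}
Let $1<p<\infty$, let $\omega$ be as above, and let $E\subset\partial\Omega\cap U$ be a Borel set with $\HH^n(E)<\infty$.
\begin{enumerate}[(a)]
\item If $\omega|_E\ll\HH^n|_E$, then $E$ contains an $n$-rectifiable set $E'$ with $\omega(E\setminus E')=0$.
\item If $\HH^n|_E\ll\omega|_E$, then $E$ is $n$-rectifiable.
\end{enumerate}
\end{theorem}

The second application is a nonlinear form of Vitushkin's conjecture. Call a compact set $E$ \emph{removable} for $\LL$ if, for every open $U$, each locally Lipschitz function in $U$ which solves $\LL u=0$ in $U\setminus E$ solves it in $U$.

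\begin{theorem}\label{t:rem}
A compact set $E\subset\R^{n+1}$ of $\sigma$-finite $\HH^n$-measure is removable for $\LL$ if and only if it is purely $n$-unrectifiable. In particular, the removability of such a set does not depend on $p$ or on $F$.
\end{theorem}

Theorems \ref{t:main} and \ref{t:rem} also hold for the minimal surface equation. Indeed, on any ball $(1+|\xi|^2)^{1/2}$ agrees with a function satisfying \eqref{e:F} for $p=2$, and the singular solutions constructed in Section \ref{s:rem} have gradient in a small ball.

For the Laplacian, Theorem \ref{t:one} is the main result of \cite{AHM}. For the Laplacian and $\HH^n(E)<\infty$, the removability of purely unrectifiable sets is due to David and Mattila \cite{DM} in the plane and to Nazarov, Tolsa and Volberg \cite{NTV2} in general; see also David's theorem on analytic capacity \cite{Da}. The proof in \cite{NTV2} combines a non-homogeneous $Tb$ theorem with \cite{NTV1} and \cite{ENV}. The converse goes back to Calder\'on's work on the Cauchy integral \cite{Ca}. Linear equations with variable coefficients are studied in \cite{PPT} and \cite{MMP}, and \cite{To} is a recent survey.

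For $p\ne2$, Lewis and Vogel \cite{LV} and Hofmann, Le, Martell and Nystr\"om \cite{HLMN} derived uniform rectifiability from scale invariant estimates for $p$-harmonic measure on Ahlfors regular boundaries. Kilpel\"ainen and Zhong \cite{KZ} characterized the removable sets for H\"older continuous $p$-harmonic functions, where only the size of the set matters. As far as we know, none of the three theorems above was known for any $p\neq2$. The gradient structure is essential in Theorem \ref{t:main}, since every positive measure with $\mu(B(x,r))\le r^n$ for all balls is the divergence of a bounded vector field \cite{PT}. We do not study the part of $\mu$ with zero density, which matters for sets of non-$\sigma$-finite measure.

The proof of Theorem \ref{t:main} has three ingredients:
\begin{itemize}
\item an identity for the stress-energy tensor, which shows that the blowups of $u$ at almost every point satisfy an additional conservation law;
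\item a blowup argument, in the spirit of Preiss \cite{Pr} and of Alt and Caffarelli \cite{AC}, which produces a blowup with constant and extremal gradient in a half-space; and
\item a Rellich estimate over a Lipschitz graph, applied after a stopping time argument.
\end{itemize}
For $p=2$, the blowups in the first item correspond to the reflectionless measures of Jaye and Nazarov \cite{JN1}, \cite{JN2}, who also exploited extremal ones. Lemma \ref{l:collapse} is a counterpart of their collapse lemma, and is related to work of Mattila and Verdera \cite{MV}. Blowups of conservation laws were used to prove rectifiability by De Lellis and Otto \cite{DO}.

The main new step is to choose an exposed point $a$ of the convex hull of the gradients of all blowups at a point. Exposedness first gives the half-space. It then gives a sign to one derivative in the equation linearized at $a$. Because of this sign, $\nabla u$ cannot drift away from $a$ at most points as the scale decreases.

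\section{Preliminaries on quasilinear equations}

We write $\bB=B(0,1)$ and $\Theta^*(\mu,x)=\limsup_{r\to0}|\mu|(B(x,r))/r^n$. A set is $n$-rectifiable if countably many Lipschitz images of $\R^n$ cover it up to an $\HH^n$-null set. By \cite[Theorem 6.9]{Ma}, for Borel sets $E$ and $s>0$,
\begin{equation}\label{e:dens}
\begin{aligned}
\Theta^*(\mu,\cdot)\ge s\text{ on }E\quad&\Longrightarrow\quad s\,\HH^n(E)\lesssim|\mu|(E),\\
\Theta^*(\mu,\cdot)\le s\text{ on }E\quad&\Longrightarrow\quad |\mu|(E)\lesssim s\,\HH^n(E).
\end{aligned}
\end{equation}

A function $v\in W^{1,p}_{loc}$ is a solution, subsolution or supersolution if $\LL v=0$, $\LL v\ge0$ or $\LL v\le0$, respectively. Since $A$ is strictly monotone, the comparison principle holds, and the minimum of two supersolutions is a supersolution. Solutions satisfy interior $C^{1,\alpha}$ estimates \cite{DB}, \cite{Tk}. These hold up to a flat piece of the boundary on which the solution is linear \cite{Li}. Where $\nabla v$ stays away from zero, a solution $v$ is smooth, with estimates, and its derivatives solve $\dv(D^2F(\nabla v)\nabla\,\cdot\,)=0$. The class \eqref{e:F} is preserved by linear changes of variables and by the substitution of $-u$ for $u$.

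Set $F_b(\xi)=F(\xi)-F(b)-A(b)\cdot(\xi-b)$. For $b$ in a compact subset of $\R^{n+1}\setminus\{0\}$ and $\xi$ in a bounded set,
\begin{equation}\label{e:taylor}
\begin{gathered}
(A(\xi)-A(b))\cdot(\xi-b)\approx F_b(\xi)\approx|\xi-b|^2,\qquad |A(\xi)-A(b)|\lesssim|\xi-b|,\\
|A(\xi)-A(b)-D^2F(b)(\xi-b)|\lesssim|\xi-b|^2.
\end{gathered}
\end{equation}
This follows from Taylor's formula when $\xi$ is near $b$, and from strict convexity and compactness otherwise. If the divergence of a bounded field is a measure, then by mollification we may integrate by parts against any compactly supported Lipschitz function.

\begin{lemma}\label{l:comp}
Let $u_j$ be uniformly Lipschitz functions converging locally uniformly to $v$ in an open set. Suppose that $\mu_j=\LL u_j$ are measures with locally uniformly bounded variation. Then $\nabla u_j\to\nabla v$ in $L^2_{loc}$, $\LL v$ is a measure, and $\mu_j\to\LL v$ weakly.
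\end{lemma}

\begin{proof}
Let $0\le\zeta\in C_c^\infty$. Testing with $\zeta(u_j-v)$ gives $\int\zeta A(\nabla u_j)\cdot\nabla(u_j-v)\to0$. Also $\int\zeta A(\nabla v)\cdot\nabla(u_j-v)\to0$, by weak convergence. By strict monotonicity, $\nabla u_j\to\nabla v$ locally in measure. The assertions follow by bounded convergence.
\end{proof}

Let $u$ be Lipschitz with $\LL u=\mu$ a measure, and let $v$ be a solution whose gradient lies in a compact subset of $\R^{n+1}\setminus\{0\}$. Testing with $\zeta^2(u-v)$ and using \eqref{e:taylor}, we get the Caccioppoli inequality
\begin{equation}\label{e:cacc}
\int\zeta^2|\nabla u-\nabla v|^2\lesssim\int|\nabla\zeta|^2|u-v|^2+\int\zeta^2|u-v|\,d|\mu|.
\end{equation}
We also need Hopf's lemma relative to a linear function.

\begin{lemma}\label{l:hopf}
Let $H$ be an open half-space with $0\in\partial H$, let $b\in\R^{n+1}$, and let $v$ be a Lipschitz subsolution in $H$ with $v(x)\le b\cdot x$. Then either $v(x)=b\cdot x$ in $H$, or there is $c>0$ such that $v(x)\le b\cdot x-c\dist(x,\partial H)$ in $H\cap\bB$.
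\end{lemma}

\begin{proof}
Let $B(z,R)\subset H$, $0<r<R$ and $M=n\Lambda^2$. For small $\ve>0$, the function
\[
b\cdot x-\ve\bigl(|x-z|^{-M}-R^{-M}\bigr)
\]
has no critical point in $\{r\le|x-z|\le R\}$, whether or not $b=0$. By \eqref{e:F} it is a supersolution there. If $v<b\cdot x$ on $\overline B(z,r)$, then for small $\ve$ it lies above $v$ in this annulus. Hence the open set $\{v<b\cdot x\}$ is either empty or all of $H$. In the second case, use the barrier with $r=1$, $R=2$ and one value of $\ve$ in all the balls tangent to $\partial H$ at points of $\overline\bB$.
\end{proof}

\section{The stress-energy identity}

Until the end of Section \ref{s:graph}, $u$, $\mu$ and $S$ are as in Theorem \ref{t:main}. As the theorem is local, we assume that $|\mu|(U)<\infty$ and that $u$ is the restriction of an $L$-Lipschitz function on $\R^{n+1}$. For $b,w,\xi\in\R^{n+1}$ define
\[
Z_{b,w}(\xi)=\bigl((\xi-b)\cdot w\bigr)\bigl(A(\xi)-A(b)\bigr)-F_b(\xi)\,w.
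\]

\begin{lemma}\label{l:stress}
There is a Borel vector field $g$ with $|g|\le L$ such that, for all $b,w\in\R^{n+1}$,
\begin{equation}\label{e:stress}
\dv Z_{b,w}(\nabla u)=\bigl((g-b)\cdot w\bigr)\,\mu\qquad\text{in }U.
\end{equation}
\end{lemma}

\begin{proof}
For $X\in C_c^\infty(U;\R^{n+1})$ and small $s$, let $u_s(x)=u(x+sX(x))$ and $J(s)=\int(F(\nabla u_s)-F(\nabla u))$. The change of variables $y=x+sX(x)$ shows that $J$ is differentiable at $0$, with
\[
J'(0)=\int\Bigl(\sum_{i,k}\partial_iu\,A_k(\nabla u)\,\partial_kX_i-F(\nabla u)\dv X\Bigr).
\]
By convexity,
\begin{equation}\label{e:convex}
J(s)\ge\int A(\nabla u)\cdot\nabla(u_s-u)=-\int(u_s-u)\,d\mu.
\end{equation}
Since $J(0)=0$ and $s$ can have either sign, $|J'(0)|\le L\int|X|\,d|\mu|$. So $J'(0)=-\int g\cdot X\,d\mu$ for some $g$ with $|g|\le L$. Taking $X=\zeta w$, we obtain
\[
\dv\bigl(\partial_wu\,A(\nabla u)-F(\nabla u)w\bigr)=(g\cdot w)\,\mu.
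\]
The field $Z_{b,w}(\nabla u)$ is the sum of the field on the left, of $-(b\cdot w)A(\nabla u)$, of the divergence free field $(A(b)\cdot\nabla u)w-\partial_wu\,A(b)$, and of a constant.
\end{proof}

For smooth $u$ one has $g=\nabla u$. In general $g$ plays the role of the principal value of the Riesz transform.

\section{Tangent functions}

Let $\mathcal X$ be the set of $L$-Lipschitz functions on $\R^{n+1}$ which vanish at $0$, with the distance given by $\|v\|=\sup_x|v(x)|/(1+|x|^2)$. This is a compact metric space, and convergence in it is locally uniform convergence. Set
\[
u_{x,r}(y)=\frac{u(x+ry)-u(x)}r,\qquad \mu_{x,r}(E)=\frac{\mu(x+rE)}{r^n},
\]
so that $\LL u_{x,r}=\mu_{x,r}$ in $(U-x)/r$. Let $\TT(x)\subset\mathcal X$ be the set of limit points of $u_{x,r}$ as $r\to0$. It is compact and invariant under $v\mapsto v_{0,r}$. We denote by $l_b$ the linear function $y\mapsto b\cdot y$.

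We call $x\in S$ \emph{typical} if it is a Lebesgue point, with respect to $|\mu|$, of $g$ and of $d\mu/d|\mu|$. Then $|\mu|$-a.e.\ point of $S$ is typical. When working at one typical point, we replace $u$ by $-u$ if necessary so that $d\mu/d|\mu|=1$ there.

Let $x$ be typical, and let $\zeta_r$ be a radially nonincreasing function supported in $B(x,r)$, equal to $1$ on $B(x,r/2)$, with $|\nabla\zeta_r|\lesssim1/r$. Since $\zeta_r$ is an average of indicators of balls centered at $x$,
\begin{equation}\label{e:leb}
\int\zeta_r\Bigl(|g-g(x)|+\Bigl|\frac{d\mu}{d|\mu|}-1\Bigr|\Bigr)d|\mu|=o(1)\int\zeta_r\,d|\mu|\qquad\text{as }r\to0.
\end{equation}

\begin{lemma}\label{l:typ}
Let $x$ be typical. Then $\Theta^*(\mu,x)<\infty$. For every $v\in\TT(x)$, $\mu_v:=\LL v$ is a nonnegative measure and
\begin{equation}\label{e:stat}
\dv Z_{g(x),w}(\nabla v)=0\qquad\text{for all }w\in\R^{n+1}.
\end{equation}
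Moreover, $\mu_v\ne0$ for some $v\in\TT(x)$.
\end{lemma}

\begin{proof}
By \eqref{e:leb}, $\int\zeta_r\,d|\mu|\le2\int\zeta_r\,d\mu=-2\int A(\nabla u)\cdot\nabla\zeta_r\lesssim r^n$ for small $r$. So the upper density is finite and Lemma \ref{l:comp} applies to the blowups. The rescalings of the negative part of $\mu$, and of $(g-g(x))\mu$, tend to zero locally in variation. This gives $\mu_v\ge0$ and, by \eqref{e:stress}, also \eqref{e:stat}. The last assertion holds because $x\in S$.
\end{proof}

Given a typical point $x$ and a unit vector $N$, put $h(s)=F(g(x)+sN)$ and
\begin{equation}\label{e:W}
W(s)=Z_{g(x),N}(g(x)+sN)\cdot N=sh'(s)-h(s)+h(0).
\end{equation}
As $h$ is strictly convex, $W$ decreases strictly on $(-\infty,0]$ and increases strictly on $[0,\infty)$.

\begin{lemma}\label{l:two}
Let $x$ be typical. Suppose that $v\in\TT(x)$ equals $l_{a^\pm}$ on $\{\pm y\cdot N>0\}$, with $a^+\ne a^-$. Then $a^\pm=g(x)+s^\pm N$ with $s^-<0<s^+$. The numbers $s^\pm$ are determined by $g(x)$, $N$ and $\theta=(A(a^+)-A(a^-))\cdot N$.
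\end{lemma}

\begin{proof}
By continuity $a^+-a^-$ is a multiple of $N$. Since $\mu_v=\theta\HH^n|_{N^\perp}\ge0$, strict monotonicity shows that this multiple and $\theta$ are positive. By \eqref{e:stat}, $Z_{g(x),w}(a^+)\cdot N=Z_{g(x),w}(a^-)\cdot N$ for every $w$. For $w\perp N$ this says that $\theta\,(a^+-g(x))\cdot w=0$. Hence $a^\pm=g(x)+s^\pm N$ with $s^-<s^+$. For $w=N$ it says that $W(s^+)=W(s^-)$. Thus $s^-<0<s^+$, and $s^-$ is a decreasing function of $s^+$. So $\theta=h'(s^+)-h'(s^-)$ is a strictly increasing function of $s^+$.
\end{proof}

The next lemma is a version of Preiss's principle that tangents to tangents are tangents \cite{Pr}.

\begin{lemma}\label{l:G}
Every Borel set $S'\subset S$ with $|\mu|(S')>0$ contains a compact set $G$ and a typical point $x_0\in G$ with the following properties.
\begin{enumerate}[(a)]
\item $|\mu|(B(y,r))\lesssim r^n$ for all $y\in G$ and $r>0$, and $|\mu|(B(x_0,r)\setminus G)=o(r^n)$ as $r\to0$.
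\item If $y_j\in G$, $y_j\to x_0$, $r_j\to0$ and $u_{y_j,r_j}\to v$, then $v\in\TT(x_0)$.
\item If $v\in\TT(x_0)$, $z\in\supp\mu_v\cup\{0\}$ and $r>0$, then $v_{z,r}\in\TT(x_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\{\Phi_k\}$ be dense in $C(\mathcal X)$. As $i\to\infty$, the Borel functions $y\mapsto\sup_{r<1/i}\Phi_k(u_{y,r})$ decrease to $\max_{\TT(y)}\Phi_k$. By the theorems of Egorov and Lusin, there is a compact set $G\subset S'$ of typical points, with $|\mu|(G)>0$, on which for each $k$ the convergence is uniform and the limit is continuous. By Lemma \ref{l:typ} we can also require the first bound in (a). Let $x_0$ be a $|\mu|$-density point of $G$. Then (a) holds.

For $v$ as in (b), we get $\Phi(v)\le\max_{\TT(x_0)}\Phi$ for $\Phi=\Phi_k$, and hence for all $\Phi\in C(\mathcal X)$. The choice $\Phi=\dist(\cdot,\TT(x_0))$ proves (b).

Finally, let $u_{x_0,r_j}\to v$ and $z\in\supp\mu_v$. By (a) and Lemma \ref{l:comp}, there are $y_j\in G$ with $(y_j-x_0)/r_j\to z$. Then $u_{y_j,rr_j}\to v_{z,r}$, so (c) follows from (b).
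\end{proof}

\section{Extremal blowups}

Fix $G$ and $x_0$ as in Lemma \ref{l:G}. Assume that $x_0=0$, and write $\TT=\TT(0)$ and $g_0=g(0)$. This section is devoted to the following lemma.

\begin{lemma}\label{l:ext}
There are vectors $a\ne0$, $e$ and $\nu$, with $|\nu|=1$ and $e\cdot\nu>0$, such that:
\begin{enumerate}[(a)]
\item No $v\in\TT$ has $\nabla v=a$ in a neighborhood of $0$.
\item $\partial_ev\le a\cdot e$ a.e., for every $v\in\TT$.
\item If $v\in\TT$ and $\nabla v=a$ in some ball, then there is $h\ge0$ such that $\nabla v=a$ in $\{x\cdot\nu>h\}$ and $\{x\cdot\nu=h\}\subset\supp\mu_v$.
\item For some $v_0\in\TT$, the conclusion of (c) holds with $h=0$.
\end{enumerate}
\end{lemma}

We first show that at most two linear functions can be blowups.

\begin{lemma}\label{l:collapse}
If $b_0\notin\{0,g_0\}$, then $l_{b_0}\notin\TT$.
\end{lemma}

\begin{proof}
Let $\EE(b,r)=\bigl(\fint_{B(0,r)}|\nabla u-b|^2\bigr)^{1/2}$. Test \eqref{e:stress} with $\zeta_r$, taking $w=g_0-b$. By \eqref{e:taylor}, $|Z_{b,w}(\xi)|\lesssim|\xi-b|^2$. So \eqref{e:leb} gives, for $r$ small and $b$ near $b_0$,
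\begin{equation}\label{e:quad}
|\mu|(B(0,r/2))\lesssim\EE(b,r)^2\,r^n.
\end{equation}

We claim that there are $\lambda\in(0,1/8)$ and $\ve>0$ such that, whenever $r$, $|b-b_0|$ and $\EE(b,r)$ are less than $\ve$, some $b'$ satisfies $\EE(b',\lambda r)\le\EE(b,r)/2$.

Suppose that no $\ve$ works for a given $\lambda$. Take counterexamples with $r_j\to0$, $b_j\to b_0$ and $0<\EE_j:=\EE(b_j,r_j)\to0$. Let $m_j$ be the affine function with gradient $b_j$ and the same mean on $\bB$ as $u_{0,r_j}$. A subsequence of $\phi_j=(u_{0,r_j}-m_j)/\EE_j$ converges to some $\phi$, weakly in $W^{1,2}(\bB)$ and strongly in $L^2(\bB)$. By \eqref{e:taylor} and \eqref{e:quad}, $\dv(D^2F(b_0)\nabla\phi)=0$ in $\frac12\bB$. If $T$ is the first order Taylor polynomial of $\phi$ at $0$, then $|\phi-T|\lesssim\lambda^2$ in $2\lambda\bB$.

Apply \eqref{e:cacc} in $2\lambda\bB$ to $u_{0,r_j}$ and $m_j+\EE_jT$. Their difference tends to zero in $L^2(\bB)$ and is uniformly Lipschitz, so it tends to zero uniformly. By \eqref{e:quad}, the last term in \eqref{e:cacc} is therefore $o(\EE_j^2)$. Hence
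\[
\limsup_{j\to\infty}\EE_j^{-1}\,\EE(b_j+\EE_j\nabla T,\lambda r_j)\lesssim\lambda,
\]
with a constant independent of $\lambda$. For small $\lambda$ this is a contradiction, and the claim follows. Note that in the claim $|b'-b|\lesssim_\lambda\EE(b,r)$, by the triangle inequality.

If $l_{b_0}\in\TT$, then by Lemma \ref{l:comp} we can make $r$ and $\EE(b_0,r)$ as small as we like. Iterating the claim gives vectors $b_k$, all close to $b_0$, with $\EE(b_k,\lambda^kr)\le2^{-k}\EE(b_0,r)$. By \eqref{e:quad}, $\Theta^*(\mu,0)=0$. This contradicts $0\in S$.
\end{proof}

\begin{lemma}\label{l:normal}
Let $a\notin\{0,g_0\}$ and $|N|=1$. If some $v\in\TT$ equals $l_a$ on $\{x\cdot N>0\}$, then $N=(a-g_0)/|a-g_0|$.
\end{lemma}

\begin{proof}
The set of such $v$ is compact and dilation invariant. On this set, minimize the bounded, lower semicontinuous quantity
\[
\alpha(v)=\sup_{x\cdot N<0}\frac{v(x)-a\cdot x}{|x\cdot N|}.
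\]
Let $v$ be a minimizer and let $b=a-\alpha(v)N$, so that $v\le l_b$ on $\{x\cdot N<0\}$. In the second alternative of Lemma \ref{l:hopf}, a blowup of $v$ at $0$ would have a smaller value of $\alpha$. Hence $v=l_b$ on $\{x\cdot N<0\}$. By Lemma \ref{l:collapse}, $b\ne a$, and Lemma \ref{l:two} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:ext}]
Let $R$ be the closure of the set of values $\nabla v(y)$, where $v\in\TT$ is differentiable at $y$. Let $K$ be the convex hull of $R\cup\{g_0\}$.

The set $K$ is not contained in the segment $[0,g_0]$. Otherwise, for some unit vector $N$, every $v\in\TT$ would satisfy $\nabla v(x)=g_0+s(x\cdot N)N$ with $s\le0$. By \eqref{e:stat} and \eqref{e:W}, $W(s)$ would be constant, so $v$ would be linear. This contradicts the last assertion of Lemma \ref{l:typ}.

A compact convex set is the closed convex hull of its exposed points. So $K$ has an exposed point $a\notin\{0,g_0\}$. Then $a\in R$, and there is a vector $e$ such that
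\begin{equation}\label{e:exposed}
\xi\cdot e<a\cdot e\qquad\text{for all }\xi\in K\setminus\{a\}.
\end{equation}
Let $\nu=(a-g_0)/|a-g_0|$. Then $e\cdot\nu>0$ and (b) holds. Part (a) follows from Lemma \ref{l:collapse} by dilation.

Now suppose that $v\in\TT$, $y\notin\supp\mu_v$ and $\nabla v(y)=a$. Let $O$ be the component of $\R^{n+1}\setminus\supp\mu_v$ containing $y$. Near any point of $O$ where $\nabla v=a$, the function $\partial_ev$ solves a linear elliptic equation and attains its maximum. So it is constant near that point, and there $\nabla v=a$ by \eqref{e:exposed}. As $v\in C^1(O)$, it follows that $\nabla v=a$ in $O$. By (a), $0\notin O$.

Let $x\in O$, and let $z\in\partial O\subset\supp\mu_v$ be a nearest boundary point. A blowup of $v$ at $z$ belongs to $\TT$, by Lemma \ref{l:G}(c). It equals $l_a$ on the half-space with inner normal $(x-z)/|x-z|$. By Lemma \ref{l:normal}, this normal is $\nu$. Therefore $\dist(\cdot,\partial O)$ has gradient $\nu$ a.e.\ in $O$, and equals $x\cdot\nu-h$ there for some $h$. This forces $O=\{x\cdot\nu>h\}$, and $h\ge0$ because $0\notin O$. In particular (c) holds.

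To prove (d), take $v_j\in\TT$ and points of differentiability $y_j$ with $\nabla v_j(y_j)\to a$. By Lemmas \ref{l:G}(c) and \ref{l:collapse}, $y_j\notin\supp\mu_{v_j}\cup\{0\}$ for large $j$. Recenter at the point of this closed set nearest to $y_j$, and rescale. We may then assume that $|y_j|=1$ and that $v_j$ is a solution in $B(y_j,1)$. By the $C^{1,\alpha}$ estimates, we obtain in the limit $v\in\TT$ and $y\notin\supp\mu_v$ with $\nabla v(y)=a$. The preceding two paragraphs apply to $v$, and we take $v_0=v_{h\nu,1}$.
\end{proof}

\section{Lipschitz graphs}\label{s:graph}

Theorem \ref{t:main} will follow from the next lemma.

\begin{lemma}\label{l:graph}
The set $G$ meets some Lipschitz graph in a set of positive $\HH^n$-measure.
\end{lemma}

Suppose that this is false. Since $e\cdot\nu>0$, a linear change of variables lets us assume that $e=\nu=(0,\dots,0,1)$. Such a change preserves the properties listed in Lemmas \ref{l:G} and \ref{l:ext}, and Lemma \ref{l:stress} applies to the new equation.

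We write $x=(x',t)$, and we denote by $Y_t$ the last component of a vector $Y$. Let $D(x',r)$ be the closed ball in $\R^n$, $D_r=D(0,r)$, $H=\{t>0\}$ and $M=D^2F(a)$.

\subsection*{The linearized problem}

Let $\FF$ be the family of solutions of $\dv(M\nabla\psi)=0$ in $H$ such that
\[
\partial_t\psi\le0\qquad\text{and}\qquad\fint_{B(r\nu,r/2)}|\nabla\psi|^2\le1\quad\text{for all }r\ge1.
\]

\begin{lemma}\label{l:lin}
The gradients of the functions in $\FF$ are locally uniformly bounded in $H$. For $\psi\in\FF$, $0<t\le1$ and $0<\tau\le1/8$,
\begin{gather}
\int_{D_1}|\nabla\psi(x',t)|\,dx'\lesssim\log\frac2t,\label{e:L1}\\
\sup_{x'\in D_{1/4}}|\partial_t\psi(x',t)|^2\lesssim t^2+t^{-2n}\int_{D_{1/2}}|\partial_t\psi(x',\tau)|\,dx'.\label{e:L2}
\end{gather}
There is $c_0>0$ such that, if $\psi\in\FF$ and $\fint_{B(\nu,1/2)}|\nabla\psi|^2\ge1/2$, then
\begin{equation}\label{e:L3}
\int_{D_{1/2}}|\nabla\psi(x',t)|^2\,dx'\ge c_0\qquad\text{for }0<t\le c_0.
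\end{equation}
\end{lemma}

\begin{proof}
The function $d=-\partial_t\psi$ is a nonnegative solution with $d(\nu)\lesssim1$. By the Poisson representation, there are $c\ge0$ and a positive measure $\sigma$ on $\R^n$ such that
\[
d(x',t)\approx ct+\int\frac{t\,d\sigma(y')}{(t+|x'-y'|)^{n+1}},\qquad c+\int\frac{d\sigma(y')}{(1+|y'|)^{n+1}}\lesssim1.
\]
Thus $d(x',t)\lesssim t+t^{-n}\sigma(D_{3/8})$ on $D_{1/4}$, while $\sigma(D_{3/8})\lesssim\min\bigl(1,\int_{D_{1/2}}d(\cdot,\tau)\bigr)$. This gives \eqref{e:L2}.

Next, $\int_{D_1}d(\cdot,t)\lesssim1$ for $t\le4$, and $|\partial_t\nabla\psi|=|\nabla d|\lesssim d/t$. Since $|\nabla\psi|\lesssim1$ on $D_1\times\{4\}$, integration in $t$ gives \eqref{e:L1}. The same argument on larger discs, together with interior estimates, gives the first assertion.

If \eqref{e:L3} fails, there are counterexamples $\psi_k$ and heights $t_k\to0$ for which the integral tends to zero. We may assume that $\nabla\psi_k\to\nabla\psi\not\equiv0$ locally uniformly in $H$. By \eqref{e:L1}, the fields $V_k=\mathbf 1_{\{t>t_k\}}\nabla\psi_k$ converge to $V=\mathbf 1_H\nabla\psi$ in $L^1(D_{1/2}\times(-1,1))$. Inside this cylinder, $\dv(MV_k)$ and $\operatorname{curl}V_k$ are measures on $\{t=t_k\}$ whose variation tends to zero. So $V$ is real analytic there. As it vanishes for $t<0$, we get $\nabla\psi\equiv0$, a contradiction.
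\end{proof}

\subsection*{The stopping time}

Choose $R_j\to0$ such that $u_j:=u_{0,R_j}$ converges to the function $v_0$ of Lemma \ref{l:ext}(d). Put $\mu_j=\mu_{0,R_j}$ and $G_j=R_j^{-1}G\cap\overline B(0,10)$. By Lemma \ref{l:G}, there are positive numbers $\ve_j\to0$ such that
\begin{equation}\label{e:eps}
\begin{gathered}
\|u_j-v_0\|\le\ve_j,\qquad|\mu_j|(B(0,10)\setminus G_j)\le\ve_j,\\
\dist((u_j)_{y,r},\TT)\le\ve_j\quad\text{for }y\in G_j,\ 0<r\le1.
\end{gathered}
\end{equation}
Set
\[
\delta_j=\ve_j^{1/4},\qquad\Psi=\frac{\nabla u_j-a}{\delta_j}.
\]
Like $\Psi$, the objects defined below depend on $j$, although we often omit it. We always assume that $j$ is large. By \eqref{e:cacc} with $v=l_a$, and because $\ve_j=o(\delta_j^2)$,
\begin{equation}\label{e:top}
\Psi\to0\quad\text{in }L^2_{loc}(H).
\end{equation}

No point of $H$ is a limit of points of $G_j$, even along a subsequence, by Lemmas \ref{l:G}(b) and \ref{l:ext}(a). Every point of $D_5\times\{0\}$ is such a limit, because it lies in $\supp\mu_{v_0}$. For $\eta=\eta_j\in(0,1]$, to be chosen, define
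\[
f(x')=\max_{y\in G_j}\bigl(y_t-\eta|x'-y'|\bigr),\qquad P(x')=(x',f(x')).
\]
Then $f$ is $\eta$-Lipschitz, $G_j$ lies on or below its graph, and $f\to0$ uniformly on $D_5$. Let $z(x')\in G_j$ attain the maximum, and let $s(x')=|x'-z(x')'|$. If $s(x')=0$, then $P(x')\in G_j$. So our assumption on $G$ gives
\begin{equation}\label{e:spos}
s(x')>0\qquad\text{for a.e.\ }x'.
\end{equation}

For $x'\in D_2$ and $0<r\le1$, call $(x',r)$ \emph{bad} if
\begin{equation}\label{e:bad1}
\fint_{B(P(x')+r\nu,\,r/2)}|\Psi|^2\ge1
\end{equation}
or
\begin{equation}\label{e:bad2}
|\mu_j|\bigl(\{y\in B(0,10)\setminus G_j:\ y'\in D(x',r)\}\bigr)\ge\delta_jr^n.
\end{equation}
Let $\ell(x')$ be the supremum of the $r$ for which $(x',r)$ is bad, with $\ell(x')=0$ if there is none. By \eqref{e:eps} and \eqref{e:top}, $\sup_{D_2}\ell\to0$. If $\ell(x')>0$, then $(x',\ell(x'))$ is bad. For positive $r\in[\ell(x'),1]$, both \eqref{e:bad1} and \eqref{e:bad2} hold with $\le$ in place of $\ge$.

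\begin{lemma}\label{l:half}
Let $x_j'\in D_2$, $z_j\in G_j$ and $0<r_j\to0$, with $r_j\ge\ell(x_j')$. Suppose that, along a subsequence, $(P(x_j')-z_j)/r_j\to q$ and $(u_j)_{z_j,r_j}\to v$. Then $q_t\ge0$, and $\nabla v=a$ in $\{t>q_t\}$.
\end{lemma}

\begin{proof}
We have $v\in\TT$, and $\nabla v=a$ in $B(q+\nu,1/2)$ because $\delta_j\to0$. Let $h\ge0$ be given by Lemma \ref{l:ext}(c), so that $(q',h)\in\supp\mu_v$. By Lemmas \ref{l:G}(a) and \ref{l:comp}, the measures $(\mu_j)_{z_j,r_j}$ converge weakly to $\mu_v$. Near $(q',h)$, the part of them coming from the complement of $G_j$ has variation at most $\delta_j$. Hence there are $y_j\in G_j$ with $(y_j-z_j)/r_j\to(q',h)$. Since $y_j$ lies on or below the graph of $f$, it follows that $h\le q_t$.
\end{proof}

\begin{lemma}\label{l:eta}
One can choose $\eta_j\to0$ so that $s\le\ell$ on $D_2$ for all large $j$.
\end{lemma}

\begin{proof}
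By a diagonal argument, it suffices to prove the inequality for fixed $\eta$ and large $j$. In this case $\eta s(x')=z(x')_t-f(x')\to0$ uniformly on $D_2$. Suppose that $s(x_j')>\ell(x_j')$ along a subsequence. Apply Lemma \ref{l:half} with $z_j=z(x_j')$ and $r_j=s(x_j')$. Then $q_t=-\eta<0$, a contradiction.
\end{proof}

We fix these $\eta_j$. Write $\Psi^{x',r}(y)=\Psi(P(x')+ry)$.

\begin{lemma}\label{l:approx}
For each compact $K\subset H$,
\[
\inf_{\psi\in\FF}\|\Psi^{x',r}-\nabla\psi\|_{L^2(K)}\to0\qquad\text{as }j\to\infty,
\]
uniformly for $x'\in D_2$ and positive $r\in[\ell(x'),1]$.
\end{lemma}

\begin{proof}
It is enough to show that any such sequence $\Psi^{x_j',r_j}$ has a subsequence converging in $L^2_{loc}(H)$ to $\nabla\psi$ for some $\psi\in\FF$. If $r_j\not\to0$, this holds with $\psi=0$, by \eqref{e:top}.

Assume that $r_j\to0$, and let $z_j=z(x_j')$. By Lemma \ref{l:eta} we may assume that $(P(x_j')-z_j)/r_j\to q$, and $q_t=0$ because $\eta_j\to0$. Take $v_j\in\TT$ within distance $\ve_j$ of $(u_j)_{z_j,r_j}$. We may assume that $v_j\to v$. By Lemma \ref{l:half}, $\nabla v=a$ in $H$.

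By Lemmas \ref{l:G}(c) and \ref{l:ext}(a), $\supp\mu_{v_j}$ eventually misses any given compact subset of $H$. By interior regularity, $\nabla v_j\to a$ in $C^\infty_{loc}(H)$. Let $w_j=(v_j-l_a)/\delta_j$. Both $w_j$ and $\partial_tw_j$ solve linear divergence form equations whose coefficients tend to $M$ in $C^\infty_{loc}(H)$. Also $\partial_tw_j\le0$, by Lemma \ref{l:ext}(b). By \eqref{e:cacc} and $\ve_j=o(\delta_j^2)$,
\[
\Psi(z_j+r_j\,\cdot\,)-\nabla w_j\to0\qquad\text{in }L^2_{loc}(H).
\]
Consequently $\limsup_j\fint_{B(q+r\nu,r/4)}|\nabla w_j|^2\lesssim1$ for each $r\ge1$. By Harnack's inequality, $\partial_tw_j$ is locally uniformly bounded in $H$. Every compact subset of $H$ has a vertical translate in $B(q+r\nu,r/8)$ for some $r\geq 1$. So the oscillation of $w_j$ is uniformly bounded on compact sets. After subtracting constants, a subsequence of $w_j$ converges in $C^\infty_{loc}(H)$ to some $w$. Then $\psi=w(q+\cdot)$ has the required properties.
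\end{proof}

Let
\[
\rho_0(x')=\sup_{y'\in D_2}\bigl(\ell(y')-|x'-y'|\bigr).
\]
This function is $1$-Lipschitz, and $\rho_0\ge\ell$ on $D_2$. By \eqref{e:spos} and Lemma \ref{l:eta}, $\rho_0(x')>0$ for a.e.\ $x'\in D_1$. For such $x'$, pick $y'$ with $\ell(y')-|x'-y'|>\rho_0(x')/2$. Then $x'\in D(y',\ell(y'))$ and
\[
\ell(y')\le\rho_0(y')\le\rho_0(x')+|x'-y'|\le2\ell(y').
\]
By the $5r$-covering lemma, some disjoint family of these discs has $\sum\ell(y')^n\ge5^{-n}$. Those for which $(y',\ell(y'))$ satisfies \eqref{e:bad2} contribute at most $\ve_j/\delta_j\to0$ to the sum. So there are finitely many disjoint discs $D(y_k',\ell_k)\subset D_{3/2}$, with $\ell_k=\ell(y_k')$, such that
\begin{equation}\label{e:family}
\sum_k\ell_k^n\gtrsim1,\qquad\fint_{B(\nu,1/2)}|\Psi^{y_k',\ell_k}|^2\ge1.
\end{equation}
Put $\rho=\max(\rho_0,\min_k\ell_k)$. Then $\rho$ is $1$-Lipschitz and bounded below, $\sup\rho\to0$, and $\ell_k\le\rho(y_k')\le2\ell_k$.

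\subsection*{Flux and Rellich estimates}

Fix $\vphi\in C_c^\infty(\R^n)$ with $\mathbf 1_{D_{3/2}}\le\vphi\le\mathbf 1_{D_2}$. For $0<\kappa<\min(1,c_0)/100$ define
\[
\Gamma_\kappa=\{\kappa\rho(x')\le t-f(x')\le8\kappa\rho(x')\},\qquad I_\kappa(h)=\int_{\Gamma_\kappa}h(x)\,\frac{\vphi(x')}{7\kappa\rho(x')}\,dx.
\]
Let $\tau$ be a second parameter in the same range. From now on $o(1)$ denotes a quantity which tends to zero as $j\to\infty$ with $\kappa,\tau$ fixed. Implicit constants do not depend on $j$, nor on $\kappa$ or $\tau$ unless this is indicated.

\begin{lemma}\label{l:layer}
We have
\begin{gather}
1\lesssim I_\kappa(|\Psi|^2)\lesssim_\kappa1,\qquad I_\kappa(|\Psi|)\lesssim\log\frac1\kappa,\qquad I_\kappa((\Psi_t)_+)=o(1),\label{e:I1}\\
I_\kappa(\Psi_t^2)\lesssim\kappa^2+\kappa^{-2n}I_\tau(|\Psi_t|)+o(1).\label{e:I2}
\end{gather}
Moreover, with $O_\kappa=\{x'\in D_2,\ f(x')+\kappa\rho(x')\le t\le2\}$,
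\begin{equation}\label{e:I3}
\int_{O_\kappa}|\Psi|^2=o(1).
\end{equation}
\end{lemma}

\begin{proof}
Consider the boxes
\[
\Sigma_\kappa^+=D_{1/4}\times[\kappa/3,13\kappa],\qquad\Sigma_\kappa^-=D_{1/2}\times[3\kappa,7\kappa/2].
\]
Recall that $\eta_j\to0$ and that $\rho$ is $1$-Lipschitz. If $r=\rho(x')$, the part of $\Gamma_\kappa$ over $D(x',r/4)$ lies in $P(x')+r\Sigma_\kappa^+$. If $r\le\rho(x')\le2r$, then $P(x')+r\Sigma_\kappa^-\subset\Gamma_\kappa$. So \eqref{e:family}, \eqref{e:L3} and Lemma \ref{l:approx} give
\[
I_\kappa(|\Psi|^2)\gtrsim\sum_k\ell_k^n\fint_{\Sigma_\kappa^-}|\Psi^{y_k',\ell_k}|^2\gtrsim1.
\]

Take a maximal family of points $x_i'\in D_2$ for which the discs $D(x_i',r_i/20)$ are disjoint, where $r_i=\rho(x_i')$. The discs $D(x_i',r_i/4)$ cover $D_2$, the discs $D(x_i',r_i/2)$ have bounded overlap, and $\sum r_i^n\lesssim1$. Let $\vphi_i^+$ and $\vphi_i^-$ be the maximum and minimum of $\vphi$ on $D(x_i',r_i/2)$. Then $\vphi_i^+-\vphi_i^-=o(1)$ uniformly in $i$. For any continuous $h\ge0$,
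\[
\sum_i\vphi_i^-r_i^n\fint_{\Sigma_\kappa^-}h(\Psi^{x_i',r_i})\lesssim I_\kappa(h(\Psi))\lesssim\sum_i\vphi_i^+r_i^n\fint_{\Sigma_\kappa^+}h(\Psi^{x_i',r_i}).
\]
The upper bounds in \eqref{e:I1} now follow from Lemmas \ref{l:lin} and \ref{l:approx}. By the same lemmas,
\[
\fint_{\Sigma_\kappa^+}|\Psi_t^{x_i',r_i}|^2\lesssim\kappa^2+\kappa^{-2n}\fint_{\Sigma_\tau^-}|\Psi_t^{x_i',r_i}|+o(1),
\]
and the last average is bounded uniformly in $i$ and $j$. Summing over $i$ gives \eqref{e:I2}.

For \eqref{e:I3}, let $0<\lambda<\kappa/2$. By \eqref{e:top}, the part of $O_\kappa$ where $t-f\ge\lambda$ contributes $o(1)$. Consider the part where $\beta\le t-f\le2\beta$, with $\beta=2^{-m}\lambda$, $m\geq1$. On its projection $\rho\le r:=2\beta/\kappa\le1$. Cover the projection by $\lesssim r^{-n}$ discs of radius $r$ centered on it, and apply Lemma \ref{l:approx} to each. This part then contributes $\lesssim_\kappa\beta$. The sum over $m$ is $\lesssim_\kappa\lambda$, and $\lambda$ is arbitrary.
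\end{proof}

\begin{proof}[Proof of Lemma \ref{l:graph}]
Let $\chi$ vanish on $(-\infty,1]$, equal $1$ on $[8,\infty)$, and be affine in between. Let $\vartheta\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, with $0\le\vartheta\le1$. We test with the Lipschitz function
\[
\zeta(x',t)=\vphi(x')\,\vartheta(t)\,\chi\Bigl(\frac{t-f(x')}{\kappa\rho(x')}\Bigr).
\]
Its support lies in $B(0,10)$ and strictly above the graph of $f$. So it misses $G_j$, and
\begin{equation}\label{e:stray}
\int\zeta\,d|\mu_j|\le\ve_j=o(\delta_j^2).
\end{equation}
Since $|\nabla f|+8\kappa|\nabla\rho|\le9\kappa$, every bounded field $Y=(Y',Y_t)$ satisfies
\begin{equation}\label{e:test}
\Bigl|\int Y\cdot\nabla\zeta-I_\kappa(Y_t)\Bigr|\lesssim\kappa I_\kappa(|Y'|)+\int_{O_\kappa}|Y|.
\end{equation}

First take $Y=\Psi_i\nu-\Psi_te_i$, where $e_i$ is the $i$-th coordinate vector and $i\le n$. This field is divergence free because $\Psi$ is a gradient. By \eqref{e:I1} and \eqref{e:I3},
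\[
|I_\kappa(\Psi_i)|\lesssim\kappa\log\frac1\kappa+o(1).
\]
Next take $Y=(A(\nabla u_j)-A(a))/\delta_j=M\Psi+O(\delta_j|\Psi|^2)$, whose divergence is $\mu_j/\delta_j$. Using also \eqref{e:stray}, we get the same bound for $|I_\kappa((M\Psi)_t)|$. As $M\nu\cdot\nu>0$, the bound holds for $|I_\kappa(\Psi_t)|$ too. But the positive part of $\Psi_t$ is negligible, by \eqref{e:I1}. Writing $\tau$ for the parameter, we conclude that
\begin{equation}\label{e:flux}
I_\tau(|\Psi_t|)\lesssim\tau\log\frac1\tau+o(1).
\end{equation}

Finally take $Y=\delta_j^{-2}Z_{a,\nu}(\nabla u_j)$. By Lemma \ref{l:stress}, $|\dv Y|\lesssim\delta_j^{-2}|\mu_j|$. By \eqref{e:taylor},
\[
|Y|\lesssim|\Psi|^2,\qquad|Y'|\lesssim|\Psi_t||\Psi|,\qquad-Y_t\ge c|\Psi|^2-C|\Psi_t||\Psi|.
\]
Hence \eqref{e:I3}, \eqref{e:stray}, \eqref{e:test} and Young's inequality give the Rellich estimate
\[
I_\kappa(|\Psi|^2)\lesssim I_\kappa(\Psi_t^2)+o(1).
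\]
Combine this with \eqref{e:I1}, \eqref{e:I2} and \eqref{e:flux}, and let $j\to\infty$. We obtain
\[
1\lesssim\kappa^2+\kappa^{-2n}\,\tau\log\frac1\tau.
\]
This is false if we choose first $\kappa$ and then $\tau$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By \eqref{e:dens}, $\HH^n|_S$ is $\sigma$-finite and absolutely continuous with respect to $|\mu|$. If $S$ were not rectifiable, it would contain a purely unrectifiable Borel set $S'$ with $|\mu|(S')>0$. This contradicts Lemmas \ref{l:G} and \ref{l:graph}.

By Lemma \ref{l:typ} and \eqref{e:dens}, $\mu|_S=\theta\HH^n|_S$ with $\theta\ne0$ a.e. Since $S$ is rectifiable, $\HH^n$-a.e.\ $x\in S$ is a typical point at which $\mu_{x,r}\to\theta(x)\HH^n|_{\nu^\perp}$ weakly, for some unit vector $\nu$. Thus every $v\in\TT(x)$ has $\mu_v=\theta(x)\HH^n|_{\nu^\perp}$.

Apply \eqref{e:convex} to $v$, with $X=\zeta w$ and $w\perp\nu$. By Rademacher's theorem on $\nu^\perp$, its right side is differentiable at $s=0$. So $J'(0)=-\int\zeta\,\partial_wv\,d\mu_v$. On the other hand, \eqref{e:stat} says that $J'(0)=-\int\zeta\,g(x)\cdot w\,d\mu_v$. Therefore $v=l_{g(x)}$ on $\nu^\perp$. The boundary $C^{1,\alpha}$ estimate, applied to $v_{0,R}$ with $R\to\infty$, shows that $v$ is linear on each side of $\nu^\perp$. By Lemma \ref{l:two}, $v$ is determined by $g(x)$, $\nu$ and $\theta(x)$. So the blowup at $x$ is unique and has the stated form.
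\end{proof}

\section{\texorpdfstring{$p$}{p}-harmonic measure}

Let $u$ and $\omega$ be as in Theorem \ref{t:one}. We use the standard theory of $p$-subharmonic functions from \cite{HKM}. We take the upper semicontinuous, $p$-subharmonic representative of $u$. It vanishes on $U\setminus\Omega$ outside a set of zero $p$-capacity, and hence $\HH^n$-a.e.\ there.

\begin{lemma}\label{l:growth}
If $u(x)=0$ and $\Theta^*(\omega,x)<\infty$, then $m(r):=\sup_{B(x,r)}u=O(r)$ as $r\to0$.
\end{lemma}

\begin{proof}
Choose $r_0$ with $\overline B(x,4r_0)\subset U$. It suffices to find $C$ such that $m(r)\le\max(Cr,m(4r)/4)$ for all $r\le r_0$. Otherwise there are $r_j\le r_0$ with $m(r_j)>jr_j$ and $m(4r_j)<4m(r_j)$. Let $u_j=u(x+r_j\,\cdot\,)/m(r_j)$ and $\omega_j=\Delta_pu_j$. Then $0\le u_j\le4$ in $4\bB$, and $\omega_j(s\bB)\lesssim j^{1-p}s^n$ for $s\le4$. By Caccioppoli's inequality, $u_j$ is bounded in $W^{1,p}(2\bB)$.

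Let $h_j\ge u_j$ be the $p$-harmonic function in $2\bB$ with the boundary values of $u_j$. Then
\[
\int_{2\bB}(A(\nabla h_j)-A(\nabla u_j))\cdot\nabla(h_j-u_j)\le4\,\omega_j(2\bB)\to0,
\]
so $h_j-u_j\to0$ in $W^{1,p}(2\bB)$. As $\sup_\bB u_j=1$, Harnack's inequality gives $h_j\ge c>0$ in $\bB$. It follows that $m_j(s):=\sup_{s\bB}u_j$ satisfies $\liminf_jm_j(s)\ge c$ for every $s\in(0,1)$.

If $p>n+1$, this contradicts $u_j(0)=0$, by Morrey's inequality. If $p\le n+1$, we use \cite[Theorem 1.6]{KM}: a nonnegative $p$-superharmonic function $w$ in $3s\bB$, with $\sigma=-\Delta_pw$, satisfies
\[
w(0)\le C\inf_{s\bB}w+C\int_0^{2s}\Bigl(\frac{\sigma(r\bB)}{r^{n+1-p}}\Bigr)^{1/(p-1)}\frac{dr}r.
\]
For $w=m_j(3s)-u_j$ this gives $m_j(s)\le(1-C^{-1})m_j(3s)+o(1)$. Hence $\limsup_jm_j(3^{-k})\le(1-C^{-1})^k$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:one}]
We claim that $\Sigma=\{x\in U:u(x)=0,\ \Theta^*(\omega,x)>0\}$ is rectifiable. Let $\Sigma_k$ be the set of $x\in\Sigma$ such that $B(x,1/k)\subset U$ and $u(y)\le k|y-x|$ in $B(x,1/k)$. By \eqref{e:dens} and Lemma \ref{l:growth}, these sets cover $\HH^n$-almost all of $\Sigma$.

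Fix $k$, write $d=\dist(\cdot,\Sigma_k)$, and define, on the open set $V=\{d<1/(4k)\}$,
\[
\widetilde u(x)=\sup_{d(y)<1/k}\bigl(u(y)-2k|x-y|\bigr).
\]
This function is $2k$-Lipschitz. Since $0\le u\le kd$ on $\{d<1/k\}$, we have $u\le\widetilde u\le kd$ in $V$, and only points with $|x-y|\le d(x)$ matter in the supremum. So $\widetilde u$ is the supremum of the $p$-subharmonic functions $u(\cdot+z)-2k|z|$ with $|z|\le1/(4k)$. Being continuous, it is $p$-subharmonic, and $\widetilde\omega=\Delta_p\widetilde u$ is a Radon measure.

Let $x\in\Sigma_k$. Caccioppoli's inequality gives $\omega(B(x,r))\lesssim r^n(m(2r)/r)^{p-1}$. As $\Theta^*(\omega,x)>0$, the function $\widetilde u$ has a nonzero blowup $v\ge0$ at $x$, with $v(0)=0$. If $\Theta^*(\widetilde\omega,x)=0$, then $v$ is $p$-harmonic by Lemma \ref{l:comp}, contrary to Harnack's inequality. So $\Theta^*(\widetilde\omega,\cdot)>0$ on $\Sigma_k$, and $\Sigma_k$ is rectifiable by Theorem \ref{t:main}. This proves the claim.

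Now $E\setminus\Sigma$ is the union of $E\cap\{u>0\}$, which is $\HH^n$-null, and of $E\cap\{\Theta^*(\omega,\cdot)=0\}$, which is $\omega$-null by \eqref{e:dens}. Both (a) and (b) follow.
\end{proof}

\section{Removable sets}\label{s:rem}

We now prove the two implications in Theorem \ref{t:rem}.

\subsection*{Purely unrectifiable sets are removable}

As in \cite{KZ}, we use an obstacle problem to produce a positive measure. Let $E$ be purely unrectifiable, and let $u$ be locally Lipschitz in $U$ and a solution in $U\setminus E$. Take a ball $B$ with $\overline B\subset U$, and let $h\in C(\overline B)$ be the solution in $B$ with the boundary values of $u$. We must show that $u=h$. If not, then by symmetry we may assume that $u<h-\ve$ somewhere, for some $\ve>0$.

The function $w=\min(u,h-\ve)$ is locally Lipschitz in $B$ and equals $h-\ve$ near $\partial B$. It is a supersolution off the compact set $E'=\{x\in E\cap B:u(x)\le h(x)-\ve\}$. Let $v$ minimize $\int_BF(\nabla v)$ among the functions $v\le w$ with $v-w\in W_0^{1,p}(B)$. Then $v$ is a subsolution. Also $\LL v\ne0$, since otherwise $v=h-\ve$.

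The function $v$ is maximal in the following sense. If $v'\le w$ is a subsolution in a ball $B'\subset B$ and $(v'-v)_+\in W_0^{1,p}(B')$, then $v'\le v$. Indeed, $v+(v'-v)_+$ is a competitor, so
\[
\int A(\nabla v')\cdot\nabla(v'-v)_+\le0\le\int A(\nabla v)\cdot\nabla(v'-v)_+,
\]
and $A$ is strictly monotone.

In a ball compactly contained in $B\setminus E'$, the solution with the boundary values of $v$ lies between $v$ and $w$, so it equals $v$. Thus $v$ is a solution, and is $C^1$, in $B\setminus E'$.

Now take a ball $B'$ with $E'\subset B'\Subset B$. Let $L'$ be a Lipschitz constant for $w$ near $\overline{B'}$ and for $v$ near $\partial B'$. For small $z$, maximality applies to $v(\cdot+z)-L'|z|$. Hence $v$ is Lipschitz in $B'$.

So $\mu=\LL v$ is a nonzero positive measure on $E'$ with $\mu(B(x,r))\lesssim r^n$. By Theorem \ref{t:main}, $E'\cap\{\Theta^*(\mu,\cdot)>0\}$ is rectifiable, and therefore null for $\HH^n$ and for $\mu$. The rest of $E'$ is $\mu$-null by \eqref{e:dens} and $\sigma$-finiteness. This is a contradiction.

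\subsection*{Other sets are not removable}

Suppose that $E$ is not purely unrectifiable. Then it meets a $C^1$ hypersurface in a set of positive measure. Fix $a\ne0$. After a linear change of variables, $D^2F(a)=I$. Let $\delta>0$ be small. There is a smooth field $Q$ on $\R^{n+1}$, with $Q(0)=0$ and $|DQ|\lesssim\delta$, such that
\[
A(a+\xi)=A(a)+\xi+Q(\xi)\qquad\text{for }|\xi|\le\delta.
\]
Translate, rotate and dilate at a density point. We may then assume that $E$ contains the graph of a $\delta$-Lipschitz function $\gamma:\R^n\to\R$ over a compact set $K\subset D_1$, where $\gamma(0)=0$ and $|K|\ge|D_1|/2$.

Let $\gamma_s$ be a standard mollification of $\gamma$ at scale $s$. For small $\ve>0$ put
\[
\lambda(t)=(t^2+\ve^2)^{1/2},\qquad\Phi(x',t)=(x',t+\gamma_{\lambda(t)}(x')),\qquad K_\ve=\Phi(K\times[-\ve,\ve]).
\]
This is the Dahlberg--Kenig--Stein change of variables; the proof of Lemma \ref{l:mass} below follows the idea of Dahlberg's bilinear estimate \cite{Dah}. Implicit constants will not depend on $\ve$ or $\delta$.

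The first derivatives of $\gamma_s(x')$ in $(x',s)$ are $O(\delta)$. Its second derivatives, multiplied by $s$, are convolutions of $\nabla\gamma$ with smooth, compactly supported kernels of mean zero at scale $s$. We use Plancherel's theorem for $|t|\ge\ve$, the bound $O(\delta/\ve)$ for $|t|\le\ve$, and $\int(\lambda'')^2\lambda\,dt\lesssim1$. This gives
\begin{equation}\label{e:Phi}
|D\Phi-I|\lesssim\delta,\qquad\int_{3\bB}|D^2\Phi|^2\lambda\lesssim\delta^2.
\end{equation}

Let $\chi$ be Lipschitz with $\mathbf 1_{[0,1/2]}\le\chi\le\mathbf 1_{[0,1]}$ on $[0,\infty)$, and let $q=n+2$. We solve an equation whose source is switched off where the gradient is large.

\begin{lemma}\label{l:fix}
There is a function $\phi$ with $\nabla\phi\in W^{1,q}(\R^{n+1})$, $|\nabla\phi|\le\delta$ and $\|\nabla\phi\|_q\lesssim\delta^2$, such that
\[
\dv(\nabla\phi+Q(\nabla\phi))=k,\qquad\text{where }k=\delta^2\ve^{-1}\chi(|\nabla\phi|/\delta)\,\mathbf 1_{K_\ve}.
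\]
\end{lemma}

\begin{proof}
Let $k\in C(K_\ve)$, extended by zero, with $0\le k\le\delta^2/\ve$. Then $\int_{B(x,r)}k\lesssim\delta^2r^n$ and $\supp k\subset2\bB$. By H\"older's inequality, $|\nabla\Delta^{-1}k(x)|^q$ is at most a constant times
\[
\int\frac{k(y)\,dy}{|x-y|^{n+1/2}}\ \Bigl(\int\frac{k(y)\,dy}{|x-y|^{n-1/(2q-2)}}\Bigr)^{q-1}.
\]
Integrating this over $4\bB$, and using $|\nabla\Delta^{-1}k(x)|\lesssim\delta^2|x|^{-n}$ elsewhere, we get $\|\nabla\Delta^{-1}k\|_q\lesssim\delta^2$.

The operator $\nabla\Delta^{-1}\dv$ is bounded on $L^q(\R^{n+1})$. By the contraction principle, the equation
\[
V=\nabla\Delta^{-1}k-\nabla\Delta^{-1}\dv Q(V)
\]
has a unique solution $V=\nabla\phi\in L^q$. It depends continuously on $k$, and $\|V\|_q\lesssim\delta^2$. Comparing $V$ with its translates gives $\|\nabla V\|_q\lesssim\|k\|_q$. So $V$ is H\"older continuous, uniformly in $k$ for fixed $\ve$, and vanishes at infinity. By Schauder's fixed point theorem, we can choose $k$ equal to $\delta^2\ve^{-1}\chi(|V|/\delta)$ on $K_\ve$.

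In the bounded open set $\{|V|>\delta\}$ we have $k=0$. There $w\cdot V$ solves $\dv((I+DQ(V))\nabla\,\cdot\,)=0$ for each unit vector $w$. By the maximum principle, this set is empty.
\end{proof}

\begin{lemma}\label{l:mass}
If $\delta$ is small enough, then $\int k\gtrsim\delta^2$.
\end{lemma}

\begin{proof}
Let $\psi=\phi\circ\Phi$ and $\widetilde k=(k\circ\Phi)\det D\Phi$. Then $\dv(\nabla\psi+Y)=\widetilde k$, where
\[
\nabla\psi+Y=(\det D\Phi)\,(D\Phi)^{-1}\bigl[(\nabla\phi+Q(\nabla\phi))\circ\Phi\bigr].
\]
Thus $|Y|\lesssim\delta^2$ and $|\nabla Y|\lesssim\delta|D^2\psi|+\delta|D^2\Phi|$. Normalize $\psi$ to have mean zero on $3\bB$, so that $\|\psi\|_{W^{1,2}(3\bB)}\lesssim\delta^2$. Let $\zeta\in C_c^\infty(3\bB)$ equal $1$ on $2\bB$, and put $\psi_0=\zeta\psi$ and $Y_0=\zeta Y$. Then $|\nabla\psi_0|\lesssim\delta$ and
\begin{equation}\label{e:psi0}
\Delta\psi_0=\widetilde k+h-\dv Y_0,\qquad\|h\|_2\lesssim\delta^2,\quad\supp h\subset3\bB.
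\end{equation}
By \eqref{e:Phi},
\[
\int|\nabla Y_0|^2\lambda\lesssim\delta^2\int|D^2\psi_0|^2\lambda+\delta^4.
\]
Integrate by parts, and use $\int\lambda''\,dt=2$ and $\int\widetilde k^2\lambda\lesssim\delta^4$. This gives
\[
\int|D^2\psi_0|^2\lambda=\int|\Delta\psi_0|^2\lambda+\int|\nabla_{x'}\psi_0|^2\lambda''\lesssim\int|\nabla Y_0|^2\lambda+\delta^2.
\]
All these integrals are finite. So, for small $\delta$,
\begin{equation}\label{e:Y}
\int|\nabla Y_0|^2\lambda\lesssim\delta^4.
\end{equation}

Fix $t_0\in[-\ve,\ve]$. Take the Fourier transform of \eqref{e:psi0} in $x'$, with dual variable $\xi$, and solve the resulting equation in $t$ with the kernel $-e^{-|\xi||t-t_0|}/(2|\xi|)$. We get
\begin{multline*}
|\widehat{\nabla\psi_0}(\xi,t_0)|\lesssim\int\bigl|(\widetilde k+h)^\wedge(\xi,t)\bigr|\,dt+|\widehat Y_0(\xi,t_0)|\\
+\sum_\pm\Bigl|\int_0^\infty|\xi|e^{-|\xi|s}\,\widehat Y_0(\xi,t_0\pm s)\,ds\Bigr|.
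\end{multline*}
After an integration by parts, the last integral equals
\[
\int_0^\infty s|\xi|e^{-|\xi|s}\bigl(|\xi|\widehat Y_0\mp\partial_t\widehat Y_0\bigr)(\xi,t_0\pm s)\,ds.
\]
By Cauchy--Schwarz, its squared modulus is $\lesssim\int|\widehat{\nabla Y_0}(\xi,t)|^2|t-t_0|\,dt$. Since $|t-t_0|\le2\lambda(t)$, Plancherel's theorem, Minkowski's inequality and \eqref{e:Y} yield
\[
\|\nabla\psi_0(\cdot,t_0)\|_{L^2(\R^n)}\lesssim\delta^2.
\]
So the set of $x'\in K$ with $|\nabla\psi(x',t_0)|>\delta/4$ has measure $\lesssim\delta^2$, which is less than $|K|/2$ for small $\delta$. At the other points of $K$ we have $k(\Phi(x',t_0))=\delta^2/\ve$. Integration in $t_0$ proves the lemma.
\end{proof}

Fix such a $\delta$, and normalize $\phi(0)=0$. The functions $u_\ve=l_a+\phi$ are uniformly Lipschitz and satisfy $\LL u_\ve=k$, with $\int k\approx\delta^2$. The support of $k$ lies within distance $O(\ve)$ of $E$. By Lemma \ref{l:comp}, along a sequence $\ve\to0$ they converge to a Lipschitz function $u$ on $\R^{n+1}$ for which $\LL u$ is a nonzero positive measure supported on $E$. Hence $E$ is not removable, and Theorem \ref{t:rem} is proved. \qed

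\end{document}
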